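# The Steinitz constant of the maximum norm is $d^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every zero-sum family in the Euclidean unit ball of $\mathbb R^d$ can be ordered so that all partial sums have maximum norm $O(\log d)$, however large the family is. Hence the Steinitz constant of $\ell_\infty^d$ is $O(\sqrt d\log d)$, which improves the classical linear bound and is optimal up to the logarithm. We also determine the exponent of the Steinitz constant of $\ell_p^d$ for every $p$. For job shops, we bound the gap between the optimal makespan and the fluid lower bound by a quantity that is independent of the number of jobs and logarithmic in the number of machines.

## 1. Introduction

The *Steinitz constant* of a norm on $\mathbb R^d$ is the least $S$ such that every finite zero-sum family in the unit ball can be ordered with all partial sums of norm at most $S$. Write $S_p(d)$ for the constant of $\ell_p^d$, and $|\cdot|$ for the Euclidean norm. It is a long-standing conjecture, going back to Bergström for $p=2$, that $S_2(d)$ and $S_\infty(d)$ are $O(\sqrt d)$; see [2, 4].

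### Previous results

- Sevastyanov, and Grinberg and Sevastyanov [7], proved $S\le d$ for every norm. Sevastyanov later obtained $d-1+1/d$; see [2].
- For $n$ vectors in the Euclidean unit ball, Banaszczyk [3] obtained partial sums of maximum norm $O(\sqrt{\log d+\log n})$ and of Euclidean norm $O(\sqrt d+\sqrt{\log n})$. See [1, 6, 10] for online and algorithmic versions. These bounds grow with $n$, so they do not bound the Steinitz constant.
- A proof of $S_2(d)=O(\sqrt d)$ was announced in 2026 [13]. For the maximum norm it gives only $S_\infty(d)=O(d)$. We do not use it.
- The proof of the Komlós conjecture [8] controls only the final signed sum. Kintali disproved its extension to all prefixes; see [9].

To my knowledge, it was open whether $S_\infty(d)=o(d)$.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Any $v_1,\dots,v_n\in\mathbb R^d$ with $|v_j|\le1$ and $\sum_jv_j=0$ can be ordered so that every partial sum has maximum norm at most $C\log(2d)$.

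Among the results above, the best bound independent of $n$ in this setting is $O(\sqrt d)$, from [13].

**Corollary 2.** There are absolute constants $c,C>0$ such that, for all $1\le p\le\infty$,
$$c\,d^{\max(1/2,1/p)}\le S_p(d)\le C\,d^{\max(1/2,1/p)}\log(2d).$$

The lower bounds are classical, and the upper bound is new for $p>2$. This settles the $o(d)$ question and gives the conjectured exponent. It does not remove the last factor $\log d$ from the conjecture $S_\infty(d)=O(\sqrt d)$.

**Corollary 3.** Consider a job shop with $m$ machines, at most $\mu$ operations per job, processing times at most $p_{\max}$, and maximum machine load $L$. It has a schedule of length
$$L+O\big(\mu^{5/2}\log(2m\mu)\big)\,p_{\max}.$$
The same holds for flexible job shops, with $L$ the value of the fluid relaxation. An $m$-machine flow shop has a permutation schedule of length $L+O(m^{3/2}\log(2m))\,p_{\max}$.

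The classical additive terms are $O(m\mu^3)p_{\max}$ for job shops and $O(m^2)p_{\max}$ for flow shops; see Sevastyanov [14].

### Method

One step of our construction resembles the period-shifted slot linking of Zheng, Qu, Cai and Mao [15], which we use for Corollary 3. They give every period its fluid share of the work. They then repair the remaining constraints by shifting operations across periods, which leaves each period's composition unchanged.

Our construction works at many time scales. The vectors are spread over windows on a circle, and each window has nearly its fluid share of the matrix $\sum_jv_jv_j^{\mathsf T}$. Shifting a small fraction of the vectors into the next window barely changes these shares, but it lets us steer the partial sums.

Each spectral band of the matrix is treated at its own time scale. Band $l$ leaves an error $O(\sqrt{\log d})\,\sigma_{il}$ in coordinate $i$, where $\sum_l\sigma_{il}^2=1$. Adding these errors directly could cost a factor $\sqrt d$. Section 3 shows how to steer the faster bands against the slower ones so that the errors add in squares.

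## 2. Splitting a family evenly

We use two published results.

**Theorem A** [7]. A zero-sum family in the Euclidean unit ball of $\mathbb R^N$ can be ordered with all partial sums of norm at most $N$.

By subtracting the mean, any $r$ vectors in the unit ball with sum $Z$ can be ordered so that the $k$th partial sum is within $2N$ of $(k/r)Z$ for every $k$.

**Theorem B** (Kulkarni, Reis and Rothvoss [10]; see also [1]). There is an absolute $c>0$ such that any finite sequence $z_1,z_2,\dots$ in a Euclidean unit ball admits random signs $\epsilon_j$ with
$$\Pr\Big(\big|\langle a,\textstyle\sum_{j\le k}\epsilon_jz_j\rangle\big|>s|a|\Big)\le2e^{-cs^2}\qquad\text{for all }k,\ a\text{ and }s>0.$$

For an ordered partition $J=J_1\cup\dots\cup J_q$, with empty parts allowed, define the *prefix errors*
$$E_b=\sum_{j\in J_1\cup\dots\cup J_b}z_j-\frac bq\sum_{j\in J}z_j .$$

**Lemma 4.** Let $(z_j)_{j\in J}$ lie in the unit ball of $\mathbb R^N$. Let $\mathcal T\subset\mathbb R^N$ be finite and nonempty, let $q$ be a power of two, and let $\tau\ge C_0\sqrt{\log(2q|\mathcal T|)}$, where $C_0$ is a large absolute constant. Put
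$$\mathcal B=\{e:\ |\langle a,e\rangle|\le\tau|a|\text{ for all }a\in\mathcal T\}.$$

(a) For every $y\in[0,1]^J$ there is $O\subseteq J$ with $\sum_{j\in O}z_j-\sum_jy_jz_j\in\mathcal B$.

(b) There is a partition into $q$ parts with all prefix errors in $\mathcal B$.

(c) For every integer $q'\ge1$ there is a partition into $q'$ parts with all prefix errors of norm at most $2N+1$.

*Proof.* By Theorem B and a union bound, any sequence of the $z_j$ can be signed so that any $q$ prescribed prefix sums lie in $\frac12\mathcal B$.

(a) We use the binary rounding of [12]. Suppose all $y_j$ are multiples of $2^{-r}$, with $r\ge1$. Sign the vectors whose $y_j$ is an odd multiple, and change those $y_j$ by $\pm2^{-r}$ accordingly. The error lies in $2^{-r}\mathcal B$, and all $y_j$ become multiples of $2^{1-r}$ in $[0,1]$. Iterating gives total error in $\mathcal B$. General $y$ follows by a limit, since there are finitely many subsets.

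(b) We use Chobanyan's rearrangement [5]. Start with one part. Given a valid partition into $r<q$ parts, choose signs so that the signed sums $\Delta_b$ over the first $b$ parts lie in $\frac12\mathcal B$. Split each part by sign, and list the pieces as $J_1^+,\dots,J_r^+,J_1^-,\dots,J_r^-$. The new prefix errors are $(E_b+\Delta_b)/2$ and $(E_b+\Delta_r-\Delta_b)/2$. Both lie in $\mathcal B$.

(c) Take the order given after Theorem A and cut it at the positions $\lfloor b|J|/q'\rfloor$. ∎

## 3. The steering lemma

Fix an integer $\Lambda\ge2$. The *level-$k$ nodes* are the multiples of $\Lambda^{-k}$ on the circle $\mathbb R/\mathbb Z$. The arcs between consecutive nodes are the *level-$k$ windows*.

A *level-$k$ path* is an $\mathbb R^d$-valued function $f$ on the circle that is affine inside each level-$k$ window. At a node $t$, both one-sided limits $f(t^\pm)$ count as values, and $f(t^+)-f(t^-)$ is the *jump*. A level-$k$ path is also a path of every higher level. If its values at the nodes lie in a convex set, then all its values do.

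Let $P_0,P_1,\dots$ be orthogonal projections onto mutually orthogonal subspaces of $\mathbb R^d$, and let $\rho>0$. Put
$$\sigma_{il}=|P_le_i|,\qquad D_l=\{x\in\operatorname{range}P_l:\ |x_i|\le\rho\,\sigma_{il}\text{ for all }i\}.$$
Each $D_l$ is convex, symmetric and compact, and its elements have norm at most $\rho\sqrt d$. If $|u|\le\rho$, then $P_lu\in D_l$.

Consider a game with rounds $l=0,1,2,\dots$. Round $l$ has three moves.

1. An adversary reveals a vector $u_t$ with $|u_t|\le\rho$ for each level-$l$ node $t$ that is not a node of a lower level.
2. If $l\ge3$, the adversary reveals a level-$l$ path $\nu_{l-3}$. It takes values in $D_{l-3}$ and has no jump at any level-$(l-3)$ node.
3. We choose a level-$l$ path $c_l$. It must take values in $6D_l$ and have jump $P_lu_t$ at every level-$l$ node $t$.

**Lemma 5.** We can play so that all values of $\sum_l(c_l+\nu_l)$ have maximum norm at most $720\rho\sqrt{\ln(2d)}$.

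*Proof.* For $l<0$ set $P_l=0$ and $c_l=\nu_l=0$. Put
$$\beta=\ln(2d),\qquad\eta=\frac{\sqrt\beta}{120\rho},\qquad s_{il}=\sum_{k\le l}\sigma_{ik}^2\le1 .$$
We use the standard hyperbolic cosine potential, discounted by variance:
$$K_l=\Big\{x:\ \sum_ie^{-\beta s_{il}}\cosh(\eta x_i)\le d\Big\}.$$
These sets are convex, contain $0$, and increase with $l$. Every $x\in K_l$ satisfies
$$\|x\|_\infty\le2\beta/\eta=240\rho\sqrt\beta.\tag{1}$$
For $x\in\mathbb R^d$ and $k>r$, define the linear functional
$$\varphi_{x,r,k}(z)=\sum_{i:\ \beta(s_{ik}-s_{ir})\le1}e^{-\beta s_{ir}}\sinh(\eta x_i)\,z_i .$$

**Claim.** Let $x\in K_r$. Suppose that vectors $z_{r+1},\dots,z_l$ satisfy, for all $r<k\le l$ and all $i$,
$$\varphi_{x,r,k}(z_k)\le0,\qquad|(z_{r+1}+\dots+z_k)_i|\le30\rho\sqrt{s_{ik}-s_{ir}} .$$
Then $x+z_{r+1}+\dots+z_l\in K_l$.

To prove the claim, fix $i$. Put $V=\beta(s_{il}-s_{ir})$ and $h=\eta\sum_k(z_k)_i$. Let $h^*$ be the same sum restricted to those $k$ with $\beta(s_{ik}-s_{ir})\le1$. These $k$ form an initial segment, so $|h|\le\sqrt V/4$ and $|h^*|\le1/4$. We have
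$$e^{\pm h-V}\le1\pm h^* .$$
Indeed, if $V\le1$, then $h=h^*$ and $V\ge h^2$, and $e^{y-y^2}\le1+y$ for $|y|\le1/2$. If $V>1$, the left side is at most $e^{-3/4}<3/4$. Therefore
$$e^{-V}\cosh(\eta x_i+h)\le\cosh(\eta x_i)+h^*\sinh(\eta x_i).$$
Multiply by $e^{-\beta s_{ir}}$ and sum over $i$. The last terms add up to $\eta\sum_k\varphi_{x,r,k}(z_k)\le0$. This proves the claim.

**The invariant.** We treat the three residue classes modulo 3 separately. Put
$$Y_l=\sum_{k\le l,\ k\equiv l\ (3)}(c_k+\nu_k).$$
We maintain the following inclusion at every point of the circle, and on both sides of every node:
$$Y_{l-3}+c_l+5D_l\subseteq K_l .\tag{2}$$
It is trivial for $l<0$. It implies that $Y_l$ takes values in $K_l$, so (1) gives the lemma.

Since $Y_{l-3}+c_l$ is a level-$l$ path, it suffices to define $c_l(t^\pm)$ and check (2) at each level-$l$ node $t$.

**The strategy at a node.** Let $b\le l$ be the first level at which $t$ is a node. Let $r$ be the largest integer with $r<b$ and $r\equiv l\pmod3$. Below, $k$ runs over $r+3,r+6,\dots,l$. For these $k$, the point $t$ is a level-$k$ node, so $\nu_k$ has no jump there.

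Put $x=Y_r(t^-)\in K_r$. We define three auxiliary quantities, each using only information available in the relevant round.

*(i) The old jump.* Put $B^\pm=3Y_r(t^\pm)-2x$, so that $B^-=x$. The path $Y_{r-3}+c_r$ has no jump at $t$, because $r<b$. By (2) for the index $r$,
$$B^+=(Y_{r-3}+c_r)(t)+3\nu_r(t^+)-2\nu_r(t^-)\in K_r .$$

*(ii) Later noise.* Put $A_r=x$. Given $A_{k-3}\in K_{k-3}\subseteq K_{k-1}$, let $a_k$ minimize $\varphi_{A_{k-3},k-1,k}$ on $15D_k$. By symmetry, this functional is nonpositive on $a_k+15D_k\subseteq30D_k$. The claim gives
$$A_{k-3}+a_k+15D_k\subseteq K_k .\tag{3}$$
Once $\nu_k$ is revealed, put $A_k=A_{k-3}+a_k+3\nu_k(t)\in K_k$.

*(iii) Later jumps.* Put
$$(z_k^-,z_k^+)=\begin{cases}(0,\ 3P_ku_t)&\text{if }\varphi_{x,r,k}(P_ku_t)\le0,\\(-3P_ku_t,\ 0)&\text{otherwise.}\end{cases}$$
In both cases $\varphi_{x,r,k}(z_k^\pm)\le0$. For either fixed superscript, the sum of these vectors up to index $k$ has the form $\pm3Pu_t$, where $P$ is a sum of some of $P_{r+1},\dots,P_k$. Its $i$th coordinate has absolute value at most
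$$3\rho|Pe_i|\le3\rho\sqrt{s_{ik}-s_{ir}}.$$
Applying the claim, with zero vectors at the other indices, gives
$$G^\pm:=x+\sum_kz_k^\pm\in K_l .$$

In round $k$ we play
$$c_k(t^\pm)=(a_k+z_k^\pm)/3 .$$
These values lie in $6D_k$, and their difference is $P_ku_t$. For every $e\in5D_l$, the definitions give
$$Y_{l-3}(t^\pm)+c_l(t^\pm)+e=\tfrac13\big[(A_{l-3}+a_l+3e)+B^\pm+G^\pm\big].$$
All three terms in the bracket lie in $K_l$, the first by (3). Convexity gives (2). ∎

## 4. Proof of Theorem 1

By adding zero coordinates, we may assume that $d$ exceeds a large absolute constant. We call the indices $1,\dots,n$ *jobs*.

### 4.1 Parameters and bands

Let $\Lambda$ be a power of two with $d^{25}\le\Lambda<2d^{25}$. Put
$$\varepsilon=d^{-5},\qquad\gamma=d^{-7},\qquad N=(d+1)^2,$$
$$\tau=C_0\sqrt{\log(2\Lambda(N+3d))},\qquad\rho=27\tau .$$
Thus $\tau\ge1$ and $\rho=O(\sqrt{\log d})$.

For a set $J$ of jobs, let $M_J=\sum_{j\in J}v_jv_j^{\mathsf T}$. Let $M$ be this matrix for the set of all jobs.

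Let $P_0$ be the spectral projection of $M$ for $[0,\Lambda^2)$. For $l\ge1$, let $P_l$ be its spectral projection for $[\Lambda^{l+1},\Lambda^{l+2})$. Set $P_l=0$ for $l<0$, and put
$$Q_k=\sum_{l\le k-3}P_l .$$

Call a level $k$ *active* if $k=0$ or if $P_l\ne0$ for some $l\in[k-3,k]$. At most $d$ projections are nonzero. Hence the active levels $0=k_0<\dots<k_S$ satisfy $S\le4d$. Also $Q_{k_S}=I$.

If $k<k'$ are consecutive active levels with $k'>k+1$, then
$$P_l=0\quad(k-2\le l<k'),\qquad\text{and so}\qquad Q_{k'}=Q_k .\tag{4}$$

### 4.2 Configurations

A *level-$k$ configuration* assigns each job either to a level-$k$ window, where it is *free*, or to a level-$k$ node, where it is *pinned*. It also includes a level-$k$ path $F$ with two properties:

- The increment of $F$ across a window is the sum of that window's free vectors.
- The jump of $F$ at a node $t$ is the sum $u_t$ of the vectors pinned there.

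Pinned jobs never move. For $s=0,\dots,S$, we construct a configuration of level $k=k_s$ satisfying the following invariants.

**(I1)** Every free job has $|Q_kv_j|\le\varepsilon$.

**(I2)** Every node carries at most $10\tau$ pinned jobs.

**(I3)** All values of $F$ have norm at most $(s+1)d^3$, and hence at most $d^5$.

**(I4)** The set $J$ of free jobs in each window satisfies
$$(1-2\gamma)^s\Lambda^{-k}M-d^3I\ \preceq\ M_J\ \preceq\ (1+2\gamma)^s\Lambda^{-k}M+d^3I .$$

Since $s\le4d$, the factors $(1\pm2\gamma)^s$ lie in $[\frac12,2]$.

Alongside the construction we play the game of Lemma 5. The adversary's vectors are the jumps $u_t$, and its paths $\nu_l$ are defined in §4.4. When the level-$k$ configuration has been built, rounds $0,\dots,k$ can be played, so $c_k$ is available.

Initially all jobs are free in the single level-0 window, and $u_0=0$. The path $c_0$ is then constant, and we take $F=c_0$. This is a configuration because $\sum_jv_j=0$. All four invariants hold.

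### 4.3 One stage

Let $k=k_s$ and $k'=k_{s+1}$. Call a free job *heavy* if $|Q_{k'}v_j|>\varepsilon$. Give each free job the feature vector
$$f_j=\big(v_j,\ v_jv_j^{\mathsf T},\ \varepsilon^{-1}Q_kv_j,\ \mathbf 1[j\text{ is heavy}]\big)\in\mathbb R^N .$$
By (I1), $|f_j|\le2$.

We apply Lemma 4 to $z_j=f_j/2$, with $q=\Lambda$. The test set consists of the coordinate vectors of $\mathbb R^N$ and the vectors $(P_le_i,0,0,0)$ for $l\in\{k-2,k-1,k\}$ and $i\le d$.

Each resulting error in a sum of features has norm at most $5d^2$. Its first block $e\in\mathbb R^d$ therefore satisfies
$$|e|\le5d^2,\qquad|Q_ke|\le5d^2\varepsilon .\tag{5}$$
In parts (a) and (b) of Lemma 4, every coordinate of the error is at most $2\tau$ in absolute value, and
$$|(P_le)_i|\le2\tau\sigma_{il}\qquad(k-2\le l\le k).\tag{6}$$
We use part (c) only when $k'>k+1$. In that case (6) holds trivially by (4).

**Step 1: shift some jobs by one window.** Put $w_k=c_k-P_kF$. This path has no jumps, since $c_k$ and $P_kF$ have the same jumps. Its values lie in the range of $P_k$ and have norm at most $2d^5$. If $k=0$, then $w_k=0$ and we skip this step.

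Suppose $k\ge1$. Consider a window with right endpoint $t$ and free set $J$. Put
$$H=M_J+2d^3I,\qquad g=H^{-1}w_k(t).$$
By (I4), $H\succeq\frac12\Lambda^{-k}M+I$. On the range of $P_k$, the eigenvalues of $M$ are at least $\Lambda^{k+1}$. Since inversion reverses the order on positive definite matrices,
$$|g|^2\le g^{\mathsf T}Hg=w_k(t)^{\mathsf T}H^{-1}w_k(t)\le\frac{2|w_k(t)|^2}{\Lambda}\le\gamma^2 .$$
Thus $y_j=\gamma-\langle v_j,g\rangle$ lies in $[0,2\gamma]$ for every $j\in J$. Moreover,
$$-\sum_{j\in J}y_jv_j=w_k(t)+\zeta_k(t),\qquad\zeta_k(t):=-\gamma\sum_{j\in J}v_j-2d^3g .$$
By (I3), $|\sum_{j\in J}v_j|\le2d^5$. Hence $|\zeta_k(t)|\le3d^{-2}$.

Use Lemma 4(a) to round $y$ to a set $O\subseteq J$. Move $O$ into the next window, and subtract $\sum_{j\in O}v_j$ from both values $F(t^\pm)$. Do this for all windows simultaneously. The result is again a level-$k$ configuration.

Extend $\zeta_k$ affinely between nodes, and put $\zeta_0=0$. Then $F$ has changed by $w_k+\zeta_k$ plus a continuous level-$k$ path whose values satisfy (5) and (6).

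Let $J'$ be the old free set of the preceding window. Up to an error of norm $10d^2$, the new second-moment matrix of our window lies between $(1-2\gamma)M_J$ and $M_J+2\gamma M_{J'}$. So every new free set $\widetilde J$ satisfies
$$(1-2\gamma)^{s+1}\Lambda^{-k}M-2d^3I\ \preceq\ M_{\widetilde J}\ \preceq\ (1+2\gamma)^{s+1}\Lambda^{-k}M+2d^3I .\tag{7}$$
This also holds when $k=0$, with $\widetilde J=J$.

**Step 2: subdivide.** Split each free set $\widetilde J$ among the $\Lambda^{k'-k}$ level-$k'$ windows inside its window. Use Lemma 4(b) if $k'=k+1$, and Lemma 4(c) otherwise.

Keep the values of $F$ at the level-$k$ nodes. At each new node, $F$ changes by the first block of the corresponding prefix error in the features. The change is therefore a continuous level-$k'$ path satisfying (5) and (6).

**Step 3: pin the heavy jobs.** If $k'>k+1$, there are no heavy jobs, by (4) and (I1).

Suppose $k'=k+1$. On the range of $Q_{k+1}$, the eigenvalues of $M$ are below $\Lambda^k$. By (7), the number of heavy jobs in $\widetilde J$ is at most
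$$\varepsilon^{-2}\operatorname{tr}(Q_{k+1}M_{\widetilde J})\le d^{11}(2+2d^3)\le\Lambda .$$
By the last coordinate of the features, each new window has at most $1+4\tau\le5\tau$ heavy jobs.

Pin these jobs at an endpoint of their window that is not a level-$k$ node. This changes $F$ only inside that window, including its inner limit at the chosen endpoint. At each point, the change is the sum of the pinned vectors times a scalar in $[-1,1]$. Any such change $e$ satisfies
$$|e|\le5\tau,\qquad|Q_ke|\le5\tau\varepsilon,\qquad|(P_le)_i|\le5\tau\sigma_{il}\quad\text{for all }l,i.$$

**The total change.** During the stage, $F$ changes by
$$w_k+\zeta_k+\xi_k,$$
where $\xi_k$ collects the errors from the three steps. It is a level-$k'$ path with no jump at any level-$k$ node, and
$$|\xi_k|\le11d^2,\qquad|Q_k\xi_k|\le11d^{-3},\qquad|(P_l\xi_k)_i|\le9\tau\sigma_{il}\quad(k-2\le l\le k).\tag{8}$$

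**The invariants persist.**

- (I1) holds because every heavy job has been pinned.
- (I2) holds because a node receives jobs only in the stage that creates it, and from at most two windows.
- For (I3), note that $F+w_k=(I-P_k)F+c_k$. The bound on $|F|$ grows by at most $6\rho\sqrt d+3d^{-2}+11d^2\le d^3$.
- For (I4), divide (7) by $\Lambda^{k'-k}$. Subdivision adds an error of norm at most $10d^2$, and pinning adds at most $5\tau$. The total additive error is at most $2d^3/\Lambda+10d^2+5\tau\le d^3$.

### 4.4 The adversary's moves are legal

Put $\xi_k=\zeta_k=0$ for every level $k$ at which no stage starts. Define
$$\nu_l=P_l(\xi_l+\xi_{l+1}+\xi_{l+2}).$$
If $P_l=0$, this path is zero. Otherwise the levels $l,\dots,l+3$ are all active. Then $\nu_l$ is a level-$(l+3)$ path with no jump at any level-$l$ node. By (8) and $\rho=27\tau$, its values lie in $D_l$.

The path $\nu_{l-3}$ depends only on stages starting below level $l$. The same is true of $u_t$ for every level-$l$ node $t$, and $|u_t|\le10\tau\le\rho$. So all the adversary's moves are legal and are known in time. Lemma 5 applies.

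### 4.5 The final ordering

Let $F$ now denote the final path. If $P_l\ne0$, then a stage starts at level $l$. Adding $w_l$ resets the $P_l$-component of the path to $c_l$, and no other $w_k$ affects that component. Hence
$$P_lF=c_l+\nu_l+\sum_{k\ge l+3}P_l\xi_k+\sum_{k\ge l}P_l\zeta_k .$$
Summing over $l$ gives
$$F=\sum_l(c_l+\nu_l)+\sum_kQ_k\xi_k+\sum_kQ_{k+3}\zeta_k .$$
There are at most $4d$ stages. The last two sums together have norm at most $4d(11d^{-3}+3d^{-2})\le1$. By Lemma 5, every value of $F$ has maximum norm at most
$$720\rho\sqrt{\ln(2d)}+1=O(\log d).$$

Go around the circle from $0$, listing the jobs at each node and in each window. Jobs pinned at the same node may come in any order.

Since $Q_{k_S}=I$, every remaining free vector has norm at most $\varepsilon$. Order each window by the consequence of Theorem A, so that its partial sums stay within $2d\varepsilon\le1$ of the corresponding segment.

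Every partial sum of the resulting list is within Euclidean distance $10\tau$ of a difference of two values of $F$. It therefore has maximum norm $O(\log d)$. ∎

## 5. Proofs of the corollaries

### Corollary 2

If $\|v\|_p\le1$, then $|v|\le d^{\max(0,\,1/2-1/p)}$. Also $\|x\|_p\le d^{1/p}\|x\|_\infty$. Theorem 1 gives the upper bound.

For completeness we recall the lower bounds. The case $d=1$ is trivial. Otherwise let $r$ be the largest power of two with $r\le d$.

For $p\le2$, take the $r$ vectors $\frac12(e_j-\mathbf 1/r)\in\mathbb R^r$. They sum to zero and have $\ell_p$-norm at most $1$. Any $r/2$ of them have a sum of norm $r^{1/p}/4$.

For $p\ge2$, take a Hadamard matrix of order $r$ whose first row is all ones, and delete that row. The columns sum to zero and have $\ell_p$-norm $(r-1)^{1/p}$. Any $r/2$ of them have a sum of Euclidean norm $r/2$. That sum has $\ell_p$-norm at least $(r-1)^{1/p}\sqrt r/2$. ∎

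### Corollary 3

We shift the $h$th operation of every job by $h-1$ periods. This is the linking device of [15], and it also appears in Sevastyanov's earlier work [14].

Scale so that $p_{\max}=1$, and assume $L>0$. Represent job $j$ by $x_j\in\mathbb R^{m\mu}$. The coordinate $x_j(i,h)$ is the length of its $h$th operation if that operation uses machine $i$, and is zero otherwise. Then $|x_j|\le\sqrt\mu$.

Let $\bar x$ be the mean of these $n$ vectors. By Theorem 1, we can number the jobs so that, for all $k$,
$$\Big\|\sum_{j\le k}(x_j-\bar x)\Big\|_\infty\le R:=2C\sqrt\mu\,\log(2m\mu).$$
Put $T=\mu(1+2R)$. Give operation $h$ of job $j$ the release time
$$r_{jh}=jL/n+(h-1)T .$$
For each $h$, the jobs with $r_{jh}$ in an interval $[a,b]$ are consecutive. The work released to machine $i$ during $[a,b]$ is therefore at most
$$\sum_{h=1}^\mu\Big[\Big(\frac{(b-a)n}{L}+1\Big)\bar x(i,h)+2R\Big]\le b-a+T .\tag{9}$$

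Let each machine process its operations in order of release, as early as the release times allow. Consider an operation released at time $b$, in a busy period that began at time $a$. All work in that busy period up to and including this operation was released in $[a,b]$. By (9), the operation finishes by $b+T$.

The job's next operation is released exactly at $b+T$, so precedence holds. The makespan is at most
$$L+\mu T=L+O\big(\mu^{5/2}\log(2m\mu)\big).$$

In a flow shop, each machine serves only one value of $h$. We may then work in $\mathbb R^m$ and take $T=1+2R$, with $R=O(\sqrt m\log(2m))$. All machines use the same job order, and the makespan is at most $L+mT$.

In a flexible job shop, first apply the rounding theorem of Lenstra, Shmoys and Tardos [11]. It turns a fractional assignment of operations with loads at most $L$ into an integral assignment with loads at most $L+p_{\max}$. Then apply the job shop bound. ∎

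## References

1. I. Aden-Ali, *Optimal online discrepancy minimization in linear time*, arXiv:2607.04388.
2. G. Ambrus and R. Heck, *A note on the Steinitz lemma*, arXiv:2505.09465.
3. W. Banaszczyk, *On series of signed vectors and their rearrangements*, Random Structures & Algorithms 40 (2012).
4. I. Bárány, *On the power of linear dependencies*, in Building Bridges, Bolyai Society Mathematical Studies 19, 31–45.
5. S. Chobanyan, *Convergence a.s. of rearranged random series in Banach space and associated inequalities*, Probability in Banach Spaces 9 (1994), 3–29.
6. K. Dutta, A. V. Jha and H. Jiang, *Near-optimal constructive bounds for $\ell_2$ prefix discrepancy and Steinitz problems via affine spectral independence*, arXiv:2604.13355.
7. V. S. Grinberg and S. V. Sevastyanov, *Value of the Steinitz constant*, Functional Analysis and Its Applications 14 (1980), 125–126.
8. S. Guo, E. X. Fang and J. Lu, *Vector balancing via directional total variation*, arXiv:2609.11189.
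9. L. Hollom, *Proving the Komlós conjecture slowly*, arXiv:2611.03427.
10. J. Kulkarni, V. Reis and T. Rothvoss, *Optimal online discrepancy minimization*, STOC 2024.
11. J. K. Lenstra, D. B. Shmoys and É. Tardos, *Approximation algorithms for scheduling unrelated parallel machines*, Mathematical Programming 46 (1990).
12. L. Lovász, J. Spencer and K. Vesztergombi, *Discrepancy of set-systems and matrices*, European Journal of Combinatorics 7 (1986).
13. OpenAI, *The Euclidean Steinitz–Bergström bound*, preprint, 2026 (cited from memory).
14. S. V. Sevastyanov, *On some geometric methods in scheduling theory: a survey*, Discrete Applied Mathematics 55 (1994), 59–82.
15. W. Zheng, W. Qu, W. Cai and J. Mao, *High-multiplicity flexible job shops: from exact recurrent fluid attainment to structure-guided finite-horizon scheduling*, arXiv preprint, August 2026.
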